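\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\PF}{\mathcal{Z}}
\newcommand{\CB}{\mathcal{U}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\Int}{\mathcal{I}}
\newcommand{\Ch}{\mathfrak{X}}
\newcommand{\Tu}{\mathbb{T}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\web}{\mathsf{w}}
\newcommand{\SYT}{\mathrm{SYT}}
\newcommand{\Des}{\mathrm{Des}}
\newcommand{\ct}{\mathrm{ct}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Conformal blocks, webs, and positivity in higher rank}
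\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the pure partition functions of the $W_N$ algebra and prove that they are positive. The result holds for every rank and any number of boundary points, throughout the range of couplings that corresponds to $8/3<\kappa<8$ for multiple SLEs, rational values included. It follows from an explicit formula, which writes the functions as an average of planar $\mathfrak{sl}_N$ webs over interlacing arrays with a positive Coulomb gas density. The same formula shows that the conformal blocks of the vector field in all unitary $W_N$ minimal models are positive on the real line.
\end{abstract}

\maketitle

\section{Introduction}

Boundary correlation functions of degenerate fields are expected to give the probabilities of the ways in which critical interfaces connect. For the Virasoro algebra, these functions have two distinguished bases: the conformal block functions and the pure partition functions of multiple SLEs. Karrila, Kyt\"ol\"a and Peltola~\cite{KKP} related the two by a $q$-analogue of Fomin's formulas. The second basis has a probabilistic meaning because its elements are positive. We prove this positivity for the $W_N$ algebras, where interfaces branch and their connectivity is described by $\mathfrak{sl}_N$ webs.

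Fix $N\ge2$. We use a parameter $\theta$ and put
\begin{equation}\label{eq:param}
k=1-\theta,\qquad q=e^{\ii\pi\theta},\qquad [a]=\frac{q^a-q^{-a}}{q-q^{-1}},
\end{equation}
with $[a]=a$ at $\theta=0$. The central charge, and the conformal weight of the degenerate field in the vector representation, are
\[
c=(N-1)\Big(1-N(N+1)\frac{\theta^2}{k}\Big),\qquad h=\frac{N-1}{2N}\big((N+1)k-N\big).
\]
Unless stated otherwise, we assume
\[
-1/N<\theta<1/N .
\]
This is the largest interval around $0$ on which the web weights $[2],\dots,[N]$ are positive. It contains the couplings of all unitary $W_N$ minimal models. For $N=2$ we have $k=4/\kappa$, and the interval is $8/3<\kappa<8$. (The parameter called $q$ in~\cite{KKP} is our $-q^{-1}$.)

Our functions depend on $n=mN$ points $x_1<\dots<x_n$. They are indexed by standard Young tableaux with $N$ rows and $m$ columns, which generalize Dyck paths. They are defined in Section~\ref{sub:def} by null-vector equations, M\"obius covariance, and an exchange relation that prescribes their fusion channels.

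The main result, Theorem~\ref{thm:main} in Section~\ref{sub:main}, states that these properties determine the pure partition functions up to a common constant. It also states that they form a basis of the solution space, and that they are strictly positive. They are the coordinates of
\[
\PF(x)=\prod_{i<j}(x_j-x_i)^{-\frac{2h}{N-1}}\int\rho(Y)\,\web(Y)\,dY ,
\]
where $Y$ is an interlacing array with top row $x$, the density $\rho(Y)$ is positive, and $\web(Y)$ is a planar web read off from the order of the points of $Y$. The integrand is non-negative in every basis in which the Hecke algebra generators have non-negative matrices. Three cases are of particular interest. The Kazhdan--Lusztig basis gives pure partition functions in every rank. For $N=3$, Kuperberg's basis gives one positive function for each reduced web. Wenzl's path basis gives the positivity of conformal blocks in the unitary minimal models. The second result, Theorem~\ref{thm:fusion} in Section~\ref{sub:fusion}, extends the positivity to boundary points carrying arbitrary fundamental representations.

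For $N=2$, positivity is known for all $\kappa\in(0,8)$, through constructions of multiple SLE~\cite{PW,Wu,AHSY,Zhan,FLPW}. The difficulty of seeing it in Coulomb gas integrals is pointed out in~\cite{PW,Pel}. For $N\ge3$ no continuum process is available to replace SLE. The closest earlier work treats $N=3$ at the single central charge $c=2$: Kenyon and Shi~\cite{KS} computed web probabilities in the triple dimer model, and Lafay, Le and Roussillon~\cite{LLR} expressed them through $W_3$ conformal blocks. The authors of~\cite{LLR} conjecture that at other central charges the $W_3$ blocks give amplitudes for probabilities in lattice web models, such as those of~\cite{LGJ}. Theorem~\ref{thm:main} provides the positive amplitudes that this conjecture requires. At $\theta=0$ our functions are polynomials up to a prefactor, and their positivity is akin to that of Kazhdan--Lusztig immanants~\cite{RS}. We know of no earlier positivity result for $N\ge3$ and $\theta\ne0$. We do not prove convergence of lattice models, and we leave positivity for $\theta\le-1/N$ open.

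The density $\rho$ is of the Dixon--Anderson type~\cite{And,OO}. Weighted sums of real chambers occur in the Selberg integrals of Tarasov--Varchenko~\cite{TV} and Warnaar~\cite{War}, and the ray contours of Section~\ref{sec:proof} are in the spirit of~\cite{FW,KP20}. The new point is that suitable ray contours collapse on the real line to webs, with all complex phases cancelling.

\section{Combinatorial preliminaries}

\subsection{Standard tableaux and Specht polynomials}

The group $\Sy_n$ acts on $\C^n$ by $(wz)_{w(j)}=z_j$. We write $s_{ij}$ for transpositions, $s_i=s_{i,i+1}$, and $\ell(w)$ for length. We put $\Delta(z)=\prod_{i<j}(z_j-z_i)$.

For a partition $\nu$ of $n$, let $S^\nu$ be the Specht module, and let $d(\nu)=\sum_i(i-1)\nu_i$. The content of a box is its column minus its row. The sum $\ct(\nu)$ of all contents is the scalar by which $\sum_{i<j}s_{ij}$ acts on $S^\nu$. We use the following classical fact, see~\cite{Ful,Sta}.

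\begin{prop}\label{prop:specht}
The module $S^\nu$ does not occur in the polynomials of degree less than $d(\nu)$, and it occurs once in degree $d(\nu)$. That copy is spanned by the products of Vandermonde determinants over the columns of the bijective fillings of $\nu$.
\end{prop}

Throughout, $m\ge1$ and $n=mN$. The rectangle with $N$ rows of length $m$ is denoted by $\lambda$, and its transpose by $\lambda'$. Thus
\[
d(\lambda)=m\tbinom N2,\qquad d(\lambda')=N\tbinom m2,\qquad \ct(\lambda)=d(\lambda')-d(\lambda),\qquad \tbinom n2=d(\lambda)+Nd(\lambda').
\]
Let $\SYT$ be the set of standard tableaux of shape $\lambda$. For $\alpha\in\SYT$, let $c_\alpha(j)$ be the content of the box of $j$. Let $\Des(\alpha)$ be the set of $i$ such that $i+1$ lies in a lower row than $i$. The tableau filled column by column is called $\alpha_\circ$. It is the only one whose descent set contains all $i<n$ with $i\notin N\Z$.

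\subsection{The Hecke algebra and its antisymmetrizers}

The Hecke algebra $\He$ has generators $T_1,\dots,T_{n-1}$, subject to the braid relations and $(T_i-q)(T_i+q^{-1})=0$. Its standard basis is $(T_w)_{w\in\Sy_n}$. The elements $E_i=T_i+q^{-1}$ satisfy $E_i^2=[2]E_i$.

A vector $v$ is \emph{antisymmetric} on an integer interval $[a,b]$ if $T_iv=qv$ for $a\le i<b$. With $s=b-a+1$, define
\[
X_{[a,b]}=q^{-\binom s2}\sum_{w\in\Sy_{[a,b]}}q^{\ell(w)}T_w,\qquad
B_{a,b}=q^{-(b-a)}\sum_{u=0}^{b-a}q^u\,T_{a+u-1}\cdots T_{a+1}T_a ,
\]
where the term $u=0$ is $1$. Decomposition into cosets gives
\begin{equation}\label{eq:coset}
X_{[a,b]}=B_{a,b}\,X_{[a+1,b]}.
\end{equation}
For $s\le N$, the element $e_{[a,b]}=X_{[a,b]}/[s]!$ is an idempotent, which projects onto the vectors antisymmetric on $[a,b]$. We put $e_\circ=e_{[1,N]}e_{[N+1,2N]}\cdots e_{[n-N+1,n]}$.

When a Hecke algebra of type $A$ is semisimple, its irreducible modules have bases indexed by standard tableaux, in which~\cite{Wen}
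\begin{equation}\label{eq:wenzl}
E_iv_\alpha=\frac{[u-1]}{[u]}\,v_\alpha+\sqrt{\frac{[u-1][u+1]}{[u]^2}}\;v_{s_i\alpha},\qquad u=c_\alpha(i+1)-c_\alpha(i).
\end{equation}
The second term is omitted when $s_i\alpha$ is not standard. In this basis $T_{j-1}\cdots T_1T_1\cdots T_{j-1}$ is diagonal, with entries $q^{-2c_\alpha(j)}$.

\begin{lem}\label{lem:limit}
If $b-a+1\le N$, then $e_{[a,b]}=\lim_{t\to\infty}\big([2]^{a-b}E_aE_{a+1}\cdots E_{b-1}\big)^t$.
\end{lem}

\begin{proof}
Since $[1],\dots,[N]>0$, the subalgebra generated by $T_a,\dots,T_{b-1}$ is semisimple. In each of its irreducible modules we have $|u|\le N-1$ in~\eqref{eq:wenzl}, so the $E_i/[2]$ are real orthogonal projections. Powers of a product of orthogonal projections converge to the projection onto their common fixed space. This space is a submodule, so it is zero except in the one-dimensional module with $T_i=q$. Hence the limit acts as $e_{[a,b]}$ in every irreducible module.
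\end{proof}

\subsection{The cell module and its positive realizations}\label{sub:real}

Let $\mathcal J\subset\He$ be the two-sided ideal generated by the elements $X_{[a,a+N]}$.

\begin{prop}\label{prop:cell}
There are integers $\mu(\beta,\alpha)\ge0$, independent of $q$, such that for every $q\neq0$ the formulas
\[
E_ib_\alpha=\begin{cases}[2]\,b_\alpha&\text{if }i\in\Des(\alpha)\\[2pt]
\sum_{\beta:\;i\in\Des(\beta)}\mu(\beta,\alpha)\,b_\beta&\text{if }i\notin\Des(\alpha)\end{cases}
\]
define an $\He$-module $M$ with basis $(b_\alpha)_{\alpha\in\SYT}$. At $q=-1$ and $q=1$, with $s_i$ acting as $T_i$, it is $S^\lambda$ and $S^{\lambda'}$, respectively. For $|\theta|<1/N$ we have $M\cong\He e_\circ/\mathcal Je_\circ$, with $e_\circ$ corresponding to $b_\circ:=b_{\alpha_\circ}$.
\end{prop}

\begin{proof}
The module $M$ is the Kazhdan--Lusztig left cell module~\cite{KL} of the longest element $w_\circ$ of $(\Sy_N)^m$. It is the quotient of $\He C'_{w_\circ}=\He e_\circ$ by the span of the $C'_w$ with $w<_Lw_\circ$. These $w$ have shapes strictly dominated by $\lambda$, so their shapes have more than $N$ rows. By Geck's comparison of the Kazhdan--Lusztig and Murphy bases~\cite{Geck}, the $C'_w$ with more than $N$ rows span $\mathcal J$. Finally, $\mathcal J\cap\He e_\circ=\mathcal Je_\circ$.
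\end{proof}

In particular, $b_\circ$ generates $M$. The vectors with $T_iv=qv$ form the image of $E_i$, which is spanned by the $b_\alpha$ with $i\in\Des(\alpha)$. Consequently $e_\circ M=\C b_\circ$.

A \emph{positive realization} is a surjective module map $\pi\colon M\to M'$, together with a basis of $M'$ in which the matrices of all $E_i$ and the vector $\pi(b_\circ)$ have non-negative entries. The main examples are the following.
\begin{enumerate}
\item[(R1)] The module $M$ itself, with the Kazhdan--Lusztig basis $(b_\alpha)$. For $N=2$ this is the basis of link patterns.
\item[(R2)] For $N=3$, Kuperberg's space of webs with $n$ boundary points of the same type, with its basis of reduced webs~\cite{Kup}. It is a copy of $M$, see~\cite{KK,FKK}. The vector $b_\circ$ consists of $m$ tripods, and $E_i$ merges and re-splits two strands. With our signs, a loop equals $[3]$, a bigon equals $[2]$ times an edge, and a square is the sum of its two resolutions. So all matrix entries are non-negative.
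\item[(R3)] For $|\theta|<1/(m+N-1)$, the module $M$ with the basis~\eqref{eq:wenzl}.
\item[(R4)] For $\theta=\pm1/L$ with an integer $L>N$, Wenzl's irreducible module~\cite{Wen}. It is given by~\eqref{eq:wenzl} on the \emph{admissible} tableaux, those whose initial shapes $\nu$ all satisfy $\nu_1-\nu_N\le L-N$. Here $|u|\le L-1$, so the entries are non-negative. The module is annihilated by $\mathcal J$ and $e_\circ v_{\alpha_\circ}=v_{\alpha_\circ}$, so it is a quotient of $M$.
\end{enumerate}

\subsection{Interlacing arrays and their webs}

Let $\Ch_p=\{x\in\R^p: x_1<\dots<x_p\}$. For $y\in\Ch_p$ and $x\in\Ch_{p+N}$, we write $y\prec x$ if
\[
x_j<y_j<x_{j+N}\qquad\text{for }1\le j\le p.
\]
Put $i_j=\#\{l:x_l<y_j\}$. When $y\prec x$, we have $j\le i_j\le j+N-1$, and we define
\begin{equation}\label{eq:W}
W(x,y)=\Big(\prod_{j=1}^p[i_j-j+1]\Big)\;e_{[1,i_1]}\,e_{[2,i_2]}\cdots e_{[p,i_p]}.
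\end{equation}
An \emph{interlacing array} with top row $x\in\Ch_n$ is a sequence $Y=(y^1\prec y^2\prec\dots\prec y^m=x)$ with $y^r\in\Ch_{rN}$. Its \emph{web} is
\[
\web(Y)=W(y^m,y^{m-1})\cdots W(y^2,y^1)\,b_\circ\in M .
\]
In the calculus of~\cite{CKM} this is a planar web. Between rows $r$ and $r+1$, a horizontal edge starts on the right with label $N$. Moving left, it emits a strand at each point of row $r+1$ and absorbs one at each point of row $r$.

We discard the null set of arrays in which two points coincide. Then $\web(Y)$ depends only on the \emph{order type} of $Y$, that is, on the total order of its points. Each order type occurs with positive volume for every $x\in\Ch_n$. Lemma~\ref{lem:limit} has the following consequence.

\begin{cor}\label{cor:nonneg}
In every positive realization, the idempotents $e_{[a,b]}$ have non-negative matrices, and $\pi(\web(Y))$ has non-negative coordinates.
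\end{cor}

\section{Conformal block functions}

\subsection{Defining properties}\label{sub:def}

The degenerate $W_N$ field in the vector representation has a null vector at level $N$. Its correlation functions satisfy equations of Calogero--Sutherland type, see~\cite{AMOS,EPSS} for background. We take the following form of the equations as a definition. For a smooth function $F$ on $\Ch_n$, put $g=\Delta^{-k(N-1)/N}F$ and
\[
g_j^{(0)}=g,\qquad g_j^{(r+1)}=\partial_jg_j^{(r)}+k\sum_{i\ne j}\frac{g_j^{(r)}-g_i^{(r)}}{x_j-x_i}.
\]
We require
\begin{align}
&g_j^{(N)}=0\qquad\text{for all }j\in\{1,\dots,n\},\tag{PDE}\label{PDE}\\
&F(x_1,\dots,x_n)=\prod_j\varphi'(x_j)^h\times F(\varphi(x_1),\dots,\varphi(x_n)),\tag{COV}\label{COV}
\end{align}
the latter for all M\"obius maps $\varphi$ of the upper half-plane with $\varphi(x_1)<\dots<\varphi(x_n)$. Written out in terms of $F$, the system~\eqref{PDE} is the BPZ system of~\cite{KKP} when $N=2$. When $N=3$, it is the $W_3$-BPZ system of~\cite{LLR} with unit valences and $\beta^2=k$. Let $\Sol$ be the space of complex solutions of~\eqref{PDE} and~\eqref{COV}.

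We show below that solutions continue analytically along all paths of distinct complex points. Let $\gamma_i$ be the path from $x\in\Ch_n$ to $s_ix$ in which $x_i$ and $x_{i+1}$ make a counterclockwise half-turn about their midpoint. We write $\psi^{\gamma_i}(x)$ for the value of a function $\psi$ at the end of this path. For an $M$-valued solution $\PF$, the \emph{exchange relation} is
\begin{equation}\tag{EXC}\label{EXC}
\big(\Delta^{k/N}\PF\big)^{\gamma_i}=T_i\;\Delta^{k/N}\PF\qquad\text{for all }i\in\{1,\dots,n-1\}.
\end{equation}
The coordinates of a non-zero solution of~\eqref{PDE}, \eqref{COV} and~\eqref{EXC} in the basis (R1) or (R2) are the \emph{pure partition functions}.

To explain this definition, recall that two neighbouring fields fuse in an antisymmetric or a symmetric channel. In these channels $\Delta^{k/N}\PF$ has exponents $\theta$ and $1-\theta$ in $x_{i+1}-x_i$. Relation~\eqref{EXC} places the first channel in the image of $E_i$ and the second in its kernel. For example, the coordinate $\PF_\alpha$ has no antisymmetric channel at $i$ unless $i\in\Des(\alpha)$.

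A \emph{conformal block function} of type $\alpha\in\SYT$ is a non-zero $\CB_\alpha\in\Sol$ with the following property: for each $j$, the function $\Delta^{k/N}\CB_\alpha$ is multiplied by $q^{-2c_\alpha(j)}$ when $x_j$ goes once counterclockwise around $x_1,\dots,x_{j-1}$. This expresses that the initial shapes of $\alpha$ label the intermediate representations.

\subsection{An upper bound for the dimension}

The next result uses the standard passage from Dunkl operators~\cite{Dun} to a first order system~\cite{Mat}. For $N=2$, a reduction of this kind is carried out in~\cite{CHW}.

\begin{prop}\label{prop:dim}
Solutions of~\eqref{PDE} are components of solutions of a linear first order system, whose coefficients are polynomial in $k$ and holomorphic off the diagonals. Moreover, $\dim\Sol\le\#\SYT$.
\end{prop}

\begin{proof}
Extend $g$ symmetrically to all real configurations of distinct points. The Dunkl operators $D_j=\partial_j+k\sum_{i\ne j}(x_j-x_i)^{-1}(1-s_{ij})$ commute and are permuted by $\Sy_n$. We have $g_j^{(r)}=D_j^rg$ on $\Ch_n$. Thus~\eqref{PDE} says that $\Phi_x(f)=(f(D)g)(x)$ is a well-defined linear form on $A=\C[t_1,\dots,t_n]/(t_1^N,\dots,t_n^N)$. It satisfies
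\begin{equation}\label{eq:first}
\partial_j\Phi_x(f)=\Phi_x(t_jf)-k\sum_{i\ne j}\frac{\Phi_x(f-s_{ij}f)}{x_j-x_i},\qquad \Phi_x(1)=g(x).
\end{equation}
This is the required system. In particular, $g$ is determined by $\Phi_x$ at one point.

Put $\epsilon(\nu)=d(\nu)+k\,\ct(\nu)$. Direct substitution gives
\begin{equation}\label{eq:degree}
-nh=\epsilon(\lambda)-\tfrac kN\tbinom n2 .
\end{equation}
So~\eqref{COV} makes $g$ homogeneous of degree $\epsilon(\lambda)-k\binom n2$. Multiply~\eqref{eq:first} by $x_j$ and sum over $j$. The result says that $\Phi_x$ vanishes on the image of the operator
\[
\mathrm{deg}+k\sum_{i<j}s_{ij}-\epsilon(\lambda)+\sum_jx_jt_j
\]
on $A$, where $\mathrm{deg}$ is the grading operator. This operator is triangular for the grading. On a copy of $S^\nu$ in degree $d$, its diagonal part is $d+k\,\ct(\nu)-\epsilon(\lambda)\ge\epsilon(\nu)-\epsilon(\lambda)$.

As $A\cong(\C^N)^{\otimes n}$, only partitions $\nu$ with at most $N$ rows occur, and $\lambda$ occurs once. Any other such $\nu$ is obtained from $\lambda$ by moving boxes upwards one at a time. Moving a box up by $u\le N-1$ rows increases $\epsilon$ by at least $k(u+1)-u$, which is positive because $k>1-1/N$. Hence the operator has corank at most $\dim S^\lambda=\#\SYT$.
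\end{proof}

\subsection{Solutions from the Knizhnik--Zamolodchikov equations}

Consider the closed tube
\[
\Tu_p=\{z\in\C^p:\Im z_1\le\dots\le\Im z_p\}.
\]
On $\Tu_n$, powers of $\Delta$ are defined by $\arg(z_j-z_i)\in[0,\pi]$ for $i<j$. The path $\gamma_i$ is homotopic to a path through the interior of $\Tu_n$. The following lemma is a case of the Drinfeld--Kohno theorem~\cite{Koh,GGOR}. We include the argument to fix conventions.

\begin{lem}\label{lem:KZ}
Let $\theta$ be irrational. On the points of $\Tu_n$ with distinct coordinates, there is a function $\Psi$ with values in the isomorphisms $S^\lambda\to M$ such that
\[
d\Psi=k\,\Psi\sum_{i<j}s_{ij}\,d\log(z_j-z_i),\qquad \Psi(s_iz)\,s_i=T_i\Psi(z)\quad\text{if }z_{i+1}-z_i>0 .
\]
Near a point $z^0$ with $z^0_i=z^0_{i+1}$ and no other equalities of imaginary parts, we have
\begin{equation}\label{eq:local}
\Psi(z)=\Psi_0\,(z_{i+1}-z_i)^{ks_i}H(z),
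\end{equation}
where $\Psi_0$ is constant, $H$ is holomorphic and invertible, and $H(s_iz)=s_iH(z)s_i$.
\end{lem}

\begin{proof}
For $k\in\C$, take the fundamental solution with values in $\mathrm{End}(S^\lambda)$ that equals $1$ at a base point. Then $\Psi(s_iz)s_i$ is another solution, so it equals $R_i\Psi(z)$. The $R_i$ satisfy the braid relations and depend holomorphically on $k$.

If $2k\notin\Z$, the residue $ks_i$ is non-resonant. Hence there is a unique factorization~\eqref{eq:local} with $H(z^0)=1$, and uniqueness gives the symmetry of $H$. It follows that $R_i$ is conjugate to $e^{\ii\pi ks_i}s_i$, whose eigenvalues are $-q^{-1}$ and $q$. So the $R_i$ define an $\He$-module, and by continuity they do so for all $k$.

At $k=0$, both this module and $M$ are $S^\lambda$. The algebra $\He$ is semisimple outside a discrete set of non-zero rational values of $k$. On the connected complement of that set, the multiplicities of the irreducibles are constant. Hence the two modules are isomorphic for irrational $k$, and we compose $\Psi$ with an isomorphism.
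\end{proof}

A function $P$ with values in an $\Sy_n$-module is \emph{equivariant} if $P(wz)=wP(z)$. Pairing $\Psi$ with a polynomial, as in the next lemma, is the Hamiltonian reduction of~\cite{FGPP}.

\begin{lem}\label{lem:reduction}
Let $\theta$ be irrational, and let $P\colon\C^n\to S^\lambda$ be an equivariant homogeneous polynomial of degree $d(\lambda)$. Then $F=\Delta^{-k/N}\Psi P$ satisfies~\eqref{PDE}, \eqref{COV} and~\eqref{EXC}.
\end{lem}

\begin{proof}
Relation~\eqref{EXC} is immediate. By Proposition~\ref{prop:specht}, the coordinates of $P$ are combinations of products of $m$ Vandermonde determinants in disjoint sets of $N$ variables. Thus $F$ is translation invariant, and it has degree $-nh$ by~\eqref{eq:degree}.

On $S^\lambda$, the sum $\sum_{i\ne j}s_{ij}$ over $i$ acts as $m-N$, the content of the only corner of $\lambda$. Therefore $\sum_jx_j^2\partial_j$ multiplies $\Delta^{-k/N}$, $\Psi$ and $P$ by $\sum_jx_j$ times $-k(n-1)/N$, $k(m-N)$ and $N-1$, respectively. These three numbers add up to $-2h$. Together with translations and dilations, this gives~\eqref{COV}.

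For~\eqref{PDE}, we have $g_j^{(r)}=\Delta^{-k}\Psi P_j^{(r)}$, where
\[
P_j^{(0)}=P,\qquad P_j^{(r+1)}=\partial_jP_j^{(r)}+k\sum_{i\ne j}\frac{s_{ij}P_j^{(r)}-P_i^{(r)}}{x_j-x_i}.
\]
By induction, $P^{(r)}_{w(j)}(wx)=wP_j^{(r)}(x)$. So each numerator vanishes on $x_i=x_j$, and $P_j^{(r)}$ is a polynomial of degree $d(\lambda)-r$. In particular, $P_n^{(N)}$ is $\Sy_{n-1}$-equivariant of degree $d(\lambda)-N$. The restriction of $S^\lambda$ to $\Sy_{n-1}$ is $S^\nu$, where $\nu$ is $\lambda$ without its corner, and $d(\nu)=d(\lambda)-N+1$. Proposition~\ref{prop:specht} forces $P_n^{(N)}=0$. By symmetry, all $P_j^{(N)}$ vanish.
\end{proof}

\section{Positivity of pure partition functions and conformal blocks}

\subsection{An integral over webs}

For an interlacing array $Y$, set
\[
\rho(Y)=\prod_{r=1}^{m-1}\Big(\Delta(y^r)^{2\theta}\prod_{j,l}\big|y^r_j-y^{r+1}_l\big|^{-\theta}\Big).
\]
Let $dY$ be Lebesgue measure on the rows $y^1,\dots,y^{m-1}$. We define
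\begin{equation}\label{eq:Z}
\Int(x)=\int\rho(Y)\,\web(Y)\,dY,\qquad \PF(x)=\Delta(x)^{\theta-k/N}\,\Int(x),
\end{equation}
where the integral is over the arrays with top row $x$. Note that $\theta-k/N=-2h/(N-1)$. For $m=1$ we have $\Int=b_\circ$.

For example, let $N=m=2$. Let $I_{ab}$ be the integral of $\rho$ over $y_1<y_2$ with $y_1\in(x_a,x_{a+1})$ and $y_2\in(x_b,x_{b+1})$. The coordinates of $\Int$ at the link patterns $\{12\}\{34\}$ and $\{14\}\{23\}$ are $I_{12}+[2]I_{22}+I_{23}$ and $I_{13}$.

\begin{lem}\label{lem:conv}
The integral $\Int(x)$ converges absolutely for $|\Re\theta|<1/N$. It is holomorphic in $\theta$ and in $x$ near $\Ch_n$. For real $\theta$, it has a limit as $x$ tends to any configuration in which at most $N$ points coincide at each location. The limit is given by the same integral.
\end{lem}

\begin{proof}
Let $\theta$ be real and fix an order type. A \emph{run} is a set of consecutive points in this order. Suppose that a run has $a_r$ points in row $r$, with $a_m\le N$, and let $S=\sum_{r<m}a_r$. The factors of $\rho$ internal to the run have total degree $\theta\gamma$, where
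\[
\gamma=\sum_{r<m}a_r(a_r-1-a_{r+1}).
\]
Put $f=S$ if $a_m\ge1$, and $f=S-1$ if $a_m=0$. We claim that
\begin{equation}\label{eq:count}
|\gamma|\le Nf .
\end{equation}
Interlacing gives $a_r-a_{r+1}\le N$, so $\gamma\le(N-1)S$. Also $\gamma\le S(S-1)$. Using the first bound when $S\ge N$ and the second otherwise, we get $\gamma\le N(S-1)$ for $S\ge1$. For the lower bound, write $\gamma=Q-S-a_{m-1}a_m$, where $Q$ is half the sum of the squared increments of the sequence $0,a_1,\dots,a_{m-1},0$. Then $Q\ge\max_{r<m}a_r$. So $\gamma\ge1-S$ if $a_m=0$, and $\gamma\ge-S-(N-1)a_{m-1}\ge-NS$ otherwise. This proves~\eqref{eq:count}.

Now let $x$ vary in a set where $x_n-x_1$ is bounded and all $x_{j+N}-x_j$ are bounded below. Split the domain into sectors according to the ordering $t_1<t_2<\cdots$ of the gaps between consecutive points. In a sector, each difference of points is comparable to the largest gap that it spans, so $\rho$ is comparable to a monomial $\prod_lt_l^{u_l}$. The largest gap inside $[x_j,x_{j+1}]$ is comparable to $x_{j+1}-x_j$, and we replace it by this constant. The other gaps, which we call free, serve as integration variables. They range over a region contained in $\{t_l\le Ct_{l+1}\text{ for all }l\}$.

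The $l$ smallest gaps join the points into runs, and each run contains exactly $f$ free gaps. Let $F_l$ be the number of free gaps among $t_1,\dots,t_l$. As long as all runs have $a_m\le N$, inequality~\eqref{eq:count} gives
\[
\sigma_l:=u_1+\dots+u_l+F_l\ge(1-N|\theta|)F_l .
\]
We eliminate $t_1,t_2,\dots$ in turn. At a free gap we have $\sigma_l>0$, and we integrate $t_l^{\sigma_l-1}$ up to $Ct_{l+1}$. At any other gap we have $\sigma_l\ge0$, and we bound $t_l^{\sigma_l}$ by $(Ct_{l+1})^{\sigma_l}$. Once a run has $a_m>N$, the current gap and all later ones are bounded above and below. Hence $\int\rho\,dY$ is bounded uniformly in $x$, and locally uniformly in $\theta$.

The same bound with $(1+\varepsilon)\theta$ in place of $\theta$ gives uniform integrability, and Vitali's theorem gives the limits. For holomorphy, rescale the variables in each $[x_j,x_{j+1}]$ to $[0,1]$. Every difference becomes a non-negative combination of the $x_{j+1}-x_j$. So for complex $x$ near a point of $\Ch_n$, the integrand is dominated by a multiple of its value at that point and at $\Re\theta$.
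\end{proof}

\subsection{The positivity result}\label{sub:main}

The analytic core of the argument is the next proposition, which is proved in Section~\ref{sec:proof}.

\begin{prop}\label{prop:core}
The function $\PF$ in~\eqref{eq:Z} satisfies~\eqref{PDE}, \eqref{COV} and~\eqref{EXC}.
\end{prop}

\begin{thm}\label{thm:main}
Let $N\ge2$, $m\ge1$ and $|\theta|<1/N$, and let $\PF$ be given by~\eqref{eq:Z}.
\begin{enumerate}
\item[(a)] The $M$-valued solutions of~\eqref{PDE}, \eqref{COV} and~\eqref{EXC} are exactly the constant multiples of $\PF$.
\item[(b)] The coordinates of $\PF$ in any basis of $M$ form a basis of $\Sol$.
\item[(c)] In every positive realization, all coordinates of $\pi(\PF(x))$ are strictly positive for all $x\in\Ch_n$.
\end{enumerate}
In particular, the pure partition functions of the Kazhdan--Lusztig basis are positive in every rank, and for $N=3$ so are those of the basis of reduced webs.
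\end{thm}

\begin{rem}
Let $N=2$ and let $\kappa$ be irrational. In the construction of~\cite{KP16,KP20}, the multiple SLE pure partition functions come from the basis of quantum group invariants dual to the link patterns. The two fusion channels at $i$ come from the singlet and triplet components at $i$. This is the relation~\eqref{EXC}. By~(a), these functions agree with ours up to a common constant.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M_0\subset M$ be the span of the values of $\PF$. Analytic continuation preserves linear relations among coordinates, so~\eqref{EXC} shows that $M_0$ is a submodule.

Arrays with $y^{r+1}_j<y^r_j<y^{r+1}_{j+1}$ for all $r$ and $j$ have $\web(Y)=b_\circ$, and they have positive volume. For any array, $e_\circ\web(Y)$ is a non-negative multiple of $b_\circ$, by Corollary~\ref{cor:nonneg} in the realization (R1). Therefore $e_\circ\PF(x)$ is a strictly positive multiple of $b_\circ$. Since $b_\circ$ generates $M$, we get $M_0=M$. The coordinates of $\PF$ are thus linearly independent, and Proposition~\ref{prop:dim} gives~(b).

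In a positive realization, each coordinate of $\pi(\Int(x))$ is a sum over order types. Each term is a non-negative constant times an integral that is strictly positive for every $x$. So the coordinate is either positive everywhere or identically zero. The second case is excluded because $M_0=M$ and $\pi$ is surjective. This proves~(c).

By~(b), any $M$-valued solution of~\eqref{PDE} and~\eqref{COV} equals $A\PF$ for some $A\in\mathrm{End}(M)$. If it satisfies~\eqref{EXC}, then $A$ commutes with $\He$. Then $Ab_\circ\in e_\circ M=\C b_\circ$, so $A$ is a scalar. This proves~(a).
\end{proof}

\subsection{Change of basis, minimal models, and connection probabilities}

\begin{cor}\label{cor:blocks}
\begin{enumerate}
\item[(a)] For irrational $\theta$, each $\alpha\in\SYT$ has a conformal block function, unique up to a constant. It is
\[
\CB_\alpha=\sum_{\beta}\mathfrak M_{\alpha,\beta}\,\PF_\beta,\qquad\text{where}\qquad b_\beta=\sum_\alpha\mathfrak M_{\alpha,\beta}\,v_\alpha
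\]
is the expansion of the Kazhdan--Lusztig basis in the basis~\eqref{eq:wenzl}. If $|\theta|<1/(m+N-1)$ and $v_{\alpha_\circ}=b_\circ$, then all $\CB_\alpha$ are strictly positive.
\item[(b)] Let $\theta=\pm1/L$ with an integer $L>N$. Then $\Sol$ has a unique irreducible subspace for the half-turn monodromies. It has a basis of strictly positive conformal block functions, one for each admissible tableau.
\end{enumerate}
\end{cor}

\begin{proof}
By~\eqref{EXC}, the loop of $x_j$ around $x_1,\dots,x_{j-1}$ acts on $\Delta^{k/N}\PF$ by $T_{j-1}\cdots T_1T_1\cdots T_{j-1}$. So the coordinates of $\PF$ in the basis~\eqref{eq:wenzl}, and those of $\pi(\PF)$ in (R4), are conformal block functions. For irrational $\theta$, the eigenvalues distinguish the tableaux, which gives uniqueness. Positivity is Theorem~\ref{thm:main}(c) for (R3) and (R4).

By Theorem~\ref{thm:main}(b), the invariant subspaces of $\Sol$ are the annihilators of the submodules of $M$. Every proper submodule is killed by $e_\circ$, since it does not contain $b_\circ$. So $M$ has a unique maximal submodule, and in case~(b) it is the kernel of the map in (R4).
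\end{proof}

For $N=2$, part~(a) gives the change of basis of~\cite{KKP}, up to the normalization of the blocks. The subspace in part~(b) carries the monodromy representation of the unitary $W_N$ minimal model.

Theorem~\ref{thm:main} also produces connection probabilities. Fix one of the bases (R1), (R2), and denote it by $(b_\alpha)$. A boundary condition is a non-zero linear form $\Lambda$ on $M$ with all $\Lambda(b_\alpha)\ge0$. An example is the evaluation of a web after gluing a fixed web to its outside. Then
\[
\mathbb P_\Lambda[\alpha]=\frac{\Lambda(b_\alpha)\,\PF_\alpha(x)}{\Lambda(\PF(x))}
\]
is a M\"obius invariant probability distribution. It can be sampled exactly. First choose an array $Y$ with density proportional to $\rho(Y)\Lambda(\web(Y))$. Then choose $\alpha$ with probability proportional to $\Lambda(b_\alpha)$ times the coefficient of $b_\alpha$ in $\web(Y)$. For $N=2$ this is the form of the loop model connection probabilities stated in~\cite{FLPW}. For $N=3$ it is the natural candidate for the scaling limits conjectured in~\cite{LLR}.

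\subsection{Other fundamental representations}\label{sub:fusion}

Cut $\{1,\dots,n\}$ into consecutive blocks of sizes $a_1,\dots,a_K\le N$. Let $J$ be the set of $i$ such that $i$ and $i+1$ lie in the same block. Fusing a block of size $a$ in the antisymmetric channel gives the field of the representation $\Lambda^a\C^N$.

\begin{thm}\label{thm:fusion}
Let $|\theta|<1/N$ and $\xi\in\Ch_K$. As the points of the $l$th block tend to $\xi_l$ for each $l$, the limit
\[
\widehat\PF(\xi)=\lim\ \prod_{\substack{i<j\\ \text{in the same block}}}(x_j-x_i)^{\frac{2h}{N-1}}\times\PF(x)
\]
exists. It is M\"obius covariant, with weight $a_l(N-a_l)h/(N-1)$ at $\xi_l$. Its coordinate at the Kazhdan--Lusztig vector $b_\alpha$ is strictly positive if $J\subset\Des(\alpha)$, and zero otherwise.
\end{thm}

\begin{proof}
Existence follows from Lemma~\ref{lem:conv}, and covariance from~\eqref{COV}. Up to a positive factor, $\widehat\PF(\xi)$ is $\Int(x^0)$, where $x^0$ is the fused configuration. Only the order types with no integration variable inside a block contribute to it, each with a strictly positive integral.

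Let $i\in J$. For these order types, none of the numbers $i_j$ in $W(x,y^{m-1})$ equals $i$. By the last assertion of Lemma~\ref{lem:collapse} below, $\web(Y)$ then lies in the image of $E_i$. This proves the vanishing.

For strict positivity we first reduce to $\theta=0$. We claim that the entry $(\beta,\alpha)$ of $e=e_{[a,b]}$ is positive exactly when two conditions hold: $\Des(\beta)\supset[a,b-1]$, and $b_\beta$ occurs in $E_{j_1}\cdots E_{j_t}b_\alpha$ for some word in $[a,b-1]$, possibly empty. Necessity follows from the description of the image of $e$ and from Lemma~\ref{lem:limit}. Sufficiency follows from $eE_{j_1}\cdots E_{j_t}=[2]^te$, $eb_\beta=b_\beta$, and non-negativity. Neither condition depends on $\theta$. So the set of positive coordinates of $\web(Y)$ does not depend on $\theta$, and we may take $\theta=0$.

Then $\rho=1$, and $\Int$ is a homogeneous polynomial of degree $N\binom m2=d(\lambda')$. By~\eqref{EXC}, it is equivariant with values in $M\cong S^{\lambda'}$. Its Laplacian is equivariant of smaller degree, so it vanishes by Proposition~\ref{prop:specht}.

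Let $e_J$ be the product of the idempotents of the blocks. Suppose $J\subset\Des(\alpha)$, and let $u$ be the $b_\alpha$-coordinate of $e_J\Int$. This is a harmonic polynomial, symmetric within each block. Since $e_J$ has non-negative entries and fixes $b_\alpha$, we have $u\ge\Int_\alpha>0$ on $\Ch_n$. By symmetry, $u\ge0$ in a full neighbourhood of $x^0$. The mean value property now gives $\Int_\alpha(x^0)=u(x^0)>0$.
\end{proof}

\section{Proof of Proposition~\ref{prop:core} by a contour method}\label{sec:proof}

The proof has four parts. We construct an integral operator along horizontal rays in the tube. We check that it preserves the exchange relation. We compute its values on the real line. Finally, we compare the result with Lemma~\ref{lem:reduction}. Until the last step, we assume that $\theta$ is irrational and $|\theta|\le1/(16n^2)$.

\subsection{Construction}

For $p\in\{N,2N,\dots,n\}$, let $\mathcal A_p$ be the space of continuous functions $f\colon\Tu_p\to M$ that are holomorphic in the interior and satisfy:
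\begin{enumerate}
\item[(A1)] $f$ has polynomial growth on each set $\{z\in\Tu_p:\Re z_j\ge-R\text{ for all }j\}$;
\item[(A2)] $f(s_iz)=q^{-1}T_if(z)$ whenever $z\in\Tu_p$ and $z_{i+1}-z_i\ge0$;
\item[(A3)] $T_lf=qf$ for all $l\notin N\Z$ with $p<l<n$.
\end{enumerate}
The constant function $b_\circ$ belongs to $\mathcal A_N$.

Let $p<n$ and $p'=p+N$. For a $p$-element set $I\subset\{1,\dots,p'\}$, let $w_I\in\Sy_{p'}$ be the permutation that maps $\{1,\dots,p\}$ increasingly onto $I$ and is increasing on the remaining indices. For $f\in\mathcal A_p$ and $z\in\Tu_{p'}$, define
\[
A_I(z)=\int_{(0,\infty)^p}\ \prod_{j=1}^p\prod_{l=1}^{p'}(y_j-z_l)^{-\theta}\prod_{j<j'}(y_{j'}-y_j)^{2\theta}\;e^{-\sum_jy_j}f(y)\,dt,\qquad y_j=z_{w_I(j)}+t_j .
\]
Note that $y\in\Tu_p$. The branches are fixed by $\arg(y_{j'}-y_j)\in[0,\pi]$ and
\[
\arg(y_j-z_l)\in[0,\pi]\ \text{ if }l\le w_I(j),\qquad \arg(y_j-z_l)\in[-\pi,0]\ \text{ if }l>w_I(j).
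\]
We set
\[
\mathcal Qf=q^{-\sum_{j=1}^p(p'-j)}\sum_Iq^{\ell(w_I)}\,T_{w_I}A_I .
\]

The integrand contains at most $2n^2$ powers of linear functions, with exponents of modulus at most $2|\theta|$. By H\"older's inequality, their product has a norm in $L^2(e^{-\sum t_j}dt)$ that is polynomially bounded in $z$. Together with (A1), this gives convergence, the bound (A1) for $\mathcal Qf$, and uniform integrability for bounded $z$. Hence $\mathcal Qf$ is continuous on $\Tu_{p'}$ and holomorphic in its interior. It satisfies (A3), because $T_{w_I}$ commutes with $T_l$ for $l>p'$.

\subsection{The exchange relation}

\begin{lem}\label{lem:exchange}
The operator $\mathcal Q$ maps $\mathcal A_p$ to $\mathcal A_{p'}$.
\end{lem}

\begin{proof}
It remains to check (A2), and by continuity we may assume $z_{i+1}-z_i>0$. Write $a=z_i$ and $b=z_{i+1}$, and order the horizontal line through them from left to right. We split the sum over $I$ into groups, and show that the contribution $G$ of each group satisfies $G(s_iz)=q^{-1}T_iG(z)$.

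Suppose first that neither $i$ nor $i+1$ lies in $I$. Then $A_I(s_iz)=A_I(z)$. Also $T_iT_{w_I}=T_{w_I}T_l$ for some $p<l<p'$. By (A3), $T_iG=qG$, as required.

Next, suppose that $i=w_I(j)$ and $i+1\notin I$. We group $I$ with $I'=s_iI$, whose coefficient is $qT_i\cdot q^{\ell(w_I)}T_{w_I}$. In both terms, $y_j$ is the only variable on a ray from $a$ or $b$. Replace $(y_j-a)^{-\theta}(y_j-b)^{-\theta}$ by its modulus. The resulting integrand is the same for $I$ and $I'$, and for $z$ and $s_iz$. Let $U$ and $V$ be its integrals over $a<y_j<b$ and over $y_j>b$, multiplied by $q^{\ell(w_I)}T_{w_I}$.

At $z$, the ray from $a$ passes below $b$, which gives the phase $q$ on $(a,b)$. At $s_iz$ it passes above $b$, which gives $q^{-1}$. Thus $G(z)=(qU+V)+qT_iV$ and $G(s_iz)=V+qT_i(q^{-1}U+V)$. That is,
\begin{equation}\label{eq:two}
G(z)=qU+(1+qT_i)V,\qquad G(s_iz)=T_iU+(1+qT_i)V .
\end{equation}
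Since $T_i(1+qT_i)=q(1+qT_i)$, the required relation follows.

Finally, suppose that $i=w_I(j)$ and $i+1=w_I(j+1)$. Then $T_{w_I}T_j=T_iT_{w_I}$. Take moduli of the four factors that join $y_j,y_{j+1}$ to $a,b$. Let $U$ and $V$ be the integrals over $a<y_j<b<y_{j+1}$ and over $b<y_j<y_{j+1}$, again multiplied by $q^{\ell(w_I)}T_{w_I}$. Reversing the order of $y_j$ and $y_{j+1}$ produces $q^2$ from $(y_{j+1}-y_j)^{2\theta}$ and $q^{-1}T_j$ from (A2). In total it multiplies these vectors by $qT_i$.

At $z$, the domain is $y_j>a$, $y_{j+1}>b$, and it contributes $qU+(1+qT_i)V$. At $s_iz$, the domain is $y_j>b$, $y_{j+1}>a$, and it contributes $q^{-1}\cdot qT_iU+(1+qT_i)V$. So~\eqref{eq:two} holds in this case too.
\end{proof}

\subsection{Collapse to the real line}

We first isolate an algebraic identity, valid for all $|\theta|<1/N$. For integers $0\le i_1\le\dots\le i_p\le p'$, let
\[
\Sigma=q^{-\sum_j(i_j-j)}\sum_wq^{\ell(w)}T_w ,
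\]
where the sum is over the $w\in\Sy_{p'}$ that are increasing on $[p+1,p']$ and satisfy $w(j)\le i_j$ for all $j\le p$.

\begin{lem}\label{lem:collapse}
Let $v\in M$ be antisymmetric on $[p+1,p']$. If $j\le i_j\le j+N-1$ for all $j$, then $\Sigma v=Wv$, with $W$ given by the right side of~\eqref{eq:W}. Otherwise $\Sigma v=0$. Moreover, if $1\le i<p'$ differs from all $i_j$, then $\Sigma v$ lies in the image of $E_i$.
\end{lem}

\begin{proof}
If some $i_j<j$, the sum is empty. Otherwise, write $w=w_1w_2\cdots w_p$ with $w_j=s_{j+u_j-1}\cdots s_j$. Here $w(j)$ is the $(u_j+1)$st smallest value not among $w(1),\dots,w(j-1)$, and $\ell(w)=\sum_ju_j$. Since the $i_j$ are non-decreasing, the conditions $w(j)\le i_j$ are equivalent to the conditions $0\le u_j\le i_j-j$. Hence
\[
\Sigma=B_{1,i_1}B_{2,i_2}\cdots B_{p,i_p}.
\]
Suppose that a vector $v'$ is antisymmetric on $[j+1,i_j]$ and that $i_j\le j+N$. Then~\eqref{eq:coset} gives $B_{j,i_j}v'=X_{[j,i_j]}v'/[i_j-j]!$. This vanishes if $i_j=j+N$, since $\mathcal JM=0$. Otherwise it equals $[i_j-j+1]\,e_{[j,i_j]}v'$. In that case it is antisymmetric on $[j,i_{j-1}]$, and $i_{j-1}\le i_j\le j-1+N$. Downward induction from $j=p$ proves the first two assertions.

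For the last one, drop the requirement that $w$ be increasing on $[p+1,p']$. This multiplies $\Sigma v$ by a power of $q$ times $[N]!\ne0$. The enlarged set of permutations is stable under $w\mapsto s_iw$, so the sum has the left factor $1+qT_i=qE_i$.
\end{proof}

\begin{lem}\label{lem:real}
For $f\in\mathcal A_p$ and $x\in\Ch_{p'}$, we have
\[
\mathcal Qf(x)=\int_{y\prec x}\Delta(y)^{2\theta}\prod_{j,l}|y_j-x_l|^{-\theta}\;e^{-\sum_jy_j}\;W(x,y)f(y)\,dy .
\]
\end{lem}

\begin{proof}
In $A_I(x)$, write $y=u\eta$ with $\eta\in\Ch_p$ and $u\in\Sy_p$. Applying (A2) along a reduced word for $u$ gives $f(y)=q^{-\ell(u)}T_uf(\eta)$. The factors $(y_{j'}-y_j)^{2\theta}$ give $q^{2\ell(u)}\Delta(\eta)^{2\theta}$.

Put $i_j=\#\{l:x_l<\eta_j\}$. If $x_l>y_j$, then $l>w_I(j)$, so the factor $(y_j-x_l)^{-\theta}$ has phase $q$. The total phase of these factors is therefore $q^{\sum_j(p'-i_j)}$, whatever $I$ and $u$ are.

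The products $w=w_Iu$ run through the permutations that are increasing on $[p+1,p']$, and $q^{\ell(w_I)+\ell(u)}T_{w_I}T_u=q^{\ell(w)}T_w$. The point $y$ lies in the domain of $A_I$ exactly when $\eta_j>x_{w(j)}$ for all $j$, that is, when $w(j)\le i_j$. Summing over $I$ and $u$, we find that the operator acting on $f(\eta)$ is $\Sigma$. By (A3), Lemma~\ref{lem:collapse} applies and finishes the proof.
\end{proof}

Let $f=\mathcal Q^{m-1}b_\circ\in\mathcal A_n$. Iterating Lemma~\ref{lem:real} gives
\begin{equation}\label{eq:f}
f(x)=\int\rho(Y)\,e^{-|Y|}\,\web(Y)\,dY\qquad\text{for }x\in\Ch_n,
\end{equation}
where $|Y|$ is the sum of all integration variables.

\subsection{Comparison with the Knizhnik--Zamolodchikov solution}

\begin{lem}\label{lem:entire}
For $f\in\mathcal A_n$, the function $G=\Psi^{-1}\Delta^\theta f$ extends to an equivariant entire function $\C^n\to S^\lambda$.
\end{lem}

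\begin{proof}
Let $\Omega\subset\R^n$ be the set of points with at most one pair of equal coordinates. Suppose that $z\in\Tu_n$, $\Im z\in\Omega$ and $z_{i+1}-z_i>0$. Then $\Delta(s_iz)^\theta=q\Delta(z)^\theta$. By (A2) and Lemma~\ref{lem:KZ}, we get $G(s_iz)=s_iG(z)$. So the rule $G(wz)=wG(z)$ extends $G$ continuously to the complement of the diagonals in $\R^n+\ii\Omega$. By Morera's theorem, the extension is holomorphic.

Consider a point of this tube on a diagonal. By equivariance we may assume that it lies in $\Tu_n$, with $\zeta:=z_{i+1}-z_i=0$. Use~\eqref{eq:local}, and split $HG=G_++G_-$ according to the eigenvalues $\pm1$ of $s_i$. Since $f$ is bounded near the point,
\[
G_+=O(|\zeta|^{\theta-k})=O(|\zeta|^{2\theta-1}),\qquad G_-=O(|\zeta|^{\theta+k})=O(|\zeta|).
\]
These bounds hold for $\Im\zeta\ge0$, and hence for all small $\zeta$, because $G_\pm(s_iz)=\pm G_\pm(z)$. Thus $G_-$ is regular. The function $G_+$ has at most a simple pole and is even in $\zeta$, so it is regular as well.

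Therefore $G$ is holomorphic on $\R^n+\ii\Omega$. The set $\Omega$ is open and connected, and its convex hull is $\R^n$. Bochner's tube theorem~\cite[Theorem~2.5.10]{Hor} states that a holomorphic function on a connected tube extends to its convex hull. So $G$ is entire, and it is equivariant by continuity.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:core}}

Apply Lemma~\ref{lem:entire} to the function~\eqref{eq:f}. There are $N\binom m2=d(\lambda')$ integration variables, and $\rho$ is homogeneous of degree $-\theta(N+1)d(\lambda')$. By dominated convergence,
\[
t^{-\delta}f(tx)\to\Int(x)\quad\text{as }t\downarrow0,\qquad\text{where }\delta=\big(1-(N+1)\theta\big)\,d(\lambda').
\]
The function $\Psi$ is homogeneous of degree $k\,\ct(\lambda)$, and
\[
\delta+\theta\tbinom n2-k\,\ct(\lambda)=d(\lambda')-\theta\,\ct(\lambda)-(1-\theta)\,\ct(\lambda)=d(\lambda).
\]
Hence, for all $x\in\Ch_n$,
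\[
t^{-d(\lambda)}G(tx)\to\Psi(x)^{-1}\Delta(x)^\theta\,\Int(x).
\]
As $G$ is entire, the limit is the homogeneous Taylor component $P$ of $G$ of degree $d(\lambda)$. This polynomial is equivariant, and $\PF=\Delta^{-k/N}\Psi P$. Lemma~\ref{lem:reduction} now gives~\eqref{PDE}, \eqref{COV} and~\eqref{EXC} for all small irrational $\theta$.

By Lemma~\ref{lem:conv}, the function $\PF$ and its derivatives in $x$ are holomorphic in $\theta$ on the strip $|\Re\theta|<1/N$. So~\eqref{PDE} and~\eqref{COV} hold throughout the strip. The continuation along $\gamma_i$ is obtained by solving the linear system~\eqref{eq:first}, whose coefficients and initial data are holomorphic in $\theta$. The matrix of $T_i$ on $M$ is holomorphic in $\theta$ too. Therefore~\eqref{EXC} also holds throughout the strip. \qed

\begin{thebibliography}{AHSY}

\bibitem[And]{And} G.~W. Anderson. A short proof of Selberg's generalized beta formula. \emph{Forum Math.} 3, 1991.

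\bibitem[AHSY]{AHSY} M.~Ang, N.~Holden, X.~Sun, and P.~Yu. Conformal welding of quantum disks and multiple SLE: the non-simple case. Preprint, 2023.

\bibitem[AMOS]{AMOS} H.~Awata, Y.~Matsuo, S.~Odake, and J.~Shiraishi. Excited states of Calogero--Sutherland model and singular vectors of the $W_N$ algebra. arXiv:hep-th/9503043.

\bibitem[CKM]{CKM} S.~Cautis, J.~Kamnitzer, and S.~Morrison. Webs and quantum skew Howe duality. \emph{Math. Ann.} 360, 2014.

\bibitem[CHW]{CHW} M.~Chen, C.~Huang, and H.~Wu. Classification of commutation relation for multi-chordal SLE. arXiv:2610.04362.

\bibitem[Dun]{Dun} C.~F. Dunkl. Differential-difference operators associated to reflection groups. \emph{Trans. Amer. Math. Soc.} 311, 1989.

\bibitem[EPSS]{EPSS} B.~Estienne, V.~Pasquier, R.~Santachiara, and D.~Serban. Conformal blocks in Virasoro and W theories: duality and the Calogero--Sutherland model. arXiv:1110.1101.

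\bibitem[FW]{FW} G.~Felder and C.~Wieczerkowski. Topological representations of the quantum group $U_q(\mathfrak{sl}_2)$. \emph{Comm. Math. Phys.} 138, 1991.

\bibitem[FLPW]{FLPW} Y.~Feng, M.~Liu, E.~Peltola, and H.~Wu. Multiple SLEs for $\kappa\in(0,8)$: Coulomb gas integrals and pure partition functions. arXiv:2406.06522.

\bibitem[FKK]{FKK} I.~Frenkel, M.~Khovanov, and A.~Kirillov, Jr. Kazhdan--Lusztig polynomials and canonical basis. \emph{Transform. Groups} 3, 1998.

\bibitem[Ful]{Ful} W.~Fulton. \emph{Young tableaux}. Cambridge University Press, 1997.

\bibitem[FGPP]{FGPP} P.~Furlan, A.~Ganchev, R.~Paunov, and V.~Petkova. Solutions of the Knizhnik--Zamolodchikov equation with rational isospins and the reduction to the minimal models. \emph{Nucl. Phys. B} 394, 1993.

\bibitem[Gec]{Geck} M.~Geck. Kazhdan--Lusztig cells and the Murphy basis. \emph{Proc. London Math. Soc.} 93, 2006. arXiv:math/0504217.

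\bibitem[GGOR]{GGOR} V.~Ginzburg, N.~Guay, E.~Opdam, and R.~Rouquier. On the category $\mathcal O$ for rational Cherednik algebras. \emph{Invent. Math.} 154, 2003.

\bibitem[H\"or]{Hor} L.~H\"ormander. \emph{An introduction to complex analysis in several variables}. North-Holland, third edition, 1990.

\bibitem[KKP]{KKP} A.~Karrila, K.~Kyt\"ol\"a, and E.~Peltola. Conformal blocks, $q$-combinatorics, and quantum group symmetry. arXiv:1709.00249.

\bibitem[KL]{KL} D.~Kazhdan and G.~Lusztig. Representations of Coxeter groups and Hecke algebras. \emph{Invent. Math.} 53, 1979.

\bibitem[KS]{KS} R.~Kenyon and H.~Shi. Planar 3-webs and the boundary measurement matrix. Preprint, 2023.

\bibitem[KK]{KK} M.~Khovanov and G.~Kuperberg. Web bases for $\mathfrak{sl}(3)$ are not dual canonical. \emph{Pacific J. Math.} 188, 1999.

\bibitem[Koh]{Koh} T.~Kohno. Monodromy representations of braid groups and Yang--Baxter equations. \emph{Ann. Inst. Fourier} 37, 1987.

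\bibitem[Kup]{Kup} G.~Kuperberg. Spiders for rank 2 Lie algebras. \emph{Comm. Math. Phys.} 180, 1996.

\bibitem[KP16]{KP16} K.~Kyt\"ol\"a and E.~Peltola. Pure partition functions of multiple SLEs. \emph{Comm. Math. Phys.} 346, 2016.

\bibitem[KP20]{KP20} K.~Kyt\"ol\"a and E.~Peltola. Conformally covariant boundary correlation functions with a quantum group. \emph{J. Eur. Math. Soc.} 22, 2020.

\bibitem[LGJ]{LGJ} A.~Lafay, A.~M. Gainutdinov, and J.~L. Jacobsen. $U_q(\mathfrak{sl}_n)$ web models and $\Z_n$ spin interfaces. arXiv:2101.00282.

\bibitem[LLR]{LLR} A.~Lafay, I.~Le, and J.~Roussillon. Degenerate conformal blocks for the $W_3$ algebra at $c=2$ and connection probabilities in the triple dimer model. arXiv:2402.12013.

\bibitem[Mat]{Mat} A.~Matsuo. Integrable connections related to zonal spherical functions. \emph{Invent. Math.} 110, 1992.

\bibitem[OO]{OO} A.~Okounkov and G.~Olshanski. Shifted Jack polynomials, binomial formula, and applications. \emph{Math. Res. Lett.} 4, 1997.

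\bibitem[Pel]{Pel} E.~Peltola. Towards a conformal field theory for Schramm--Loewner evolutions. arXiv:1910.05796.

\bibitem[PW]{PW} E.~Peltola and H.~Wu. Global and local multiple SLEs for $\kappa\le4$ and connection probabilities for level lines of GFF. arXiv:1703.00898.

\bibitem[RS]{RS} B.~Rhoades and M.~Skandera. Kazhdan--Lusztig immanants and products of matrix minors. \emph{J. Algebra} 304, 2006.

\bibitem[Sta]{Sta} R.~P. Stanley. Invariants of finite groups and their applications to combinatorics. \emph{Bull. Amer. Math. Soc.} 1, 1979.

\bibitem[TV]{TV} V.~Tarasov and A.~Varchenko. Selberg-type integrals associated with $\mathfrak{sl}_3$. \emph{Lett. Math. Phys.} 65, 2003.

\bibitem[War]{War} S.~O. Warnaar. A Selberg integral for the Lie algebra $A_n$. \emph{Acta Math.} 203, 2009.

\bibitem[Wen]{Wen} H.~Wenzl. Hecke algebras of type $A_n$ and subfactors. \emph{Invent. Math.} 92, 1988.

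\bibitem[Wu]{Wu} H.~Wu. Hypergeometric SLE: conformal Markov characterization and applications. \emph{Comm. Math. Phys.} 374, 2020.

\bibitem[Zha]{Zhan} D.~Zhan. Existence and uniqueness of nonsimple multiple SLE. \emph{J. Stat. Phys.} 191, 2024.

\end{thebibliography}

\end{document}
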